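\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Qb{\bar{\mathbb Q}}
\def\CC{{\mathcal C}}
\def\MM{{\mathcal M}}
\def\W{{\mathfrak W}}
\def\a{{\mathfrak a}}
\def\Lie{\mathrm{Lie}}
\def\Sp{\mathrm{Sp}}
\def\ind{\mathrm{ind}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{sect}[thm]{}
\newtheorem{rem}[thm]{Remark}

\title[Linear independence on hyperelliptic curves]{Linear independence of algebraic points on almost all hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Fix an integer $g\ge 2$. Let $f(x)$ be a monic polynomial of degree $2g+1$ over a field of characteristic zero, with distinct roots $\alpha_1,\dots,\alpha_{2g+1}$. Denote by $\CC=\CC_f$ the genus $g$ curve $y^2=f(x)$, completed by one point $\infty$, and by $J$ its jacobian. We regard $\CC$ as a subvariety of $J$, with $\infty$ as the origin. The sums of $d$ points of $\CC$ form a subvariety $\Theta_d\subset J$, and $\Theta=\Theta_{g-1}$ is the theta divisor.

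Two kinds of linear relations hold on every such curve. The Weierstrass points $\infty$ and $\W_l=(\alpha_l,0)$ are killed by $2$, and $P+\iota P=0$ for the hyperelliptic involution $\iota$. In order to discard them, call a tuple $(P_1,\dots,P_d)$ of points of $\CC$ {\sl admissible} if no $P_i$ is a Weierstrass point and the $x(P_i)$ are distinct. There are always linearly dependent admissible $g$-tuples, because $\Theta_g=J$ and torsion points are dense. Our aim is to show that on almost every curve over a number field there is no relation at all among $g/2$ or fewer admissible points, whatever their degrees and whatever the coefficients.

Let $K$ be a number field with ring of integers $O_K$. Order the squarefree polynomials $f=x^{2g+1}+c_1x^{2g}+\dots+c_{2g+1}\in O_K[x]$ by $\max|\sigma(c_i)|^{1/i}$, where $\sigma$ runs through the complex embeddings of $K$. The words {\sl almost all} refer to a set of density one for this ordering.

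\begin{thm}
\label{main}
For almost all $f$, every admissible tuple of at most $g/2$ points of $\CC_f(\Qb)$ is linearly independent over $\Z$ in $J(\Qb)$.
\end{thm}

\begin{thm}
\label{theta}
For almost all $f$, every torsion point of $J(\Qb)$ that lies on $\Theta$ has order $1$ or $2$.
\end{thm}

Theorem \ref{main} gives the exact form of the Mordell--Lang theorem in small rank.

\begin{cor}
\label{ML}
For almost all $f$ the following assertions hold.
\begin{itemize}
\item[(i)] Every subgroup $\Gamma\subset J(\Qb)$ of rank $r<[g/2]$ satisfies
$$\#(\CC(\Qb)\cap\Gamma)\le 2r+2g+2,$$
and for each such $r$ equality is attained.
\item[(ii)] Let $K'/K$ be any finite extension and $\CC'$ any quadratic twist of $\CC$ over $K'$, possibly the trivial one. If its jacobian has rank $r<[g/2]$ over $K'$, then $\CC'(K')$ contains at most $2r$ non-Weierstrass points.
\item[(iii)] If $g\ge4$ and $P\in\CC(\Qb)$ is not a Weierstrass point, then $mP\notin\CC$ for all $m\ge 2$.
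\end{itemize}
\end{cor}

Earlier results of this kind concern torsion on the {\sl generic} curve, whose branch points are algebraically independent. B. Poonen and M. Stoll \cite[Th. 7.1]{PS} proved that its torsion points are the Weierstrass points. Yu. Zarhin \cite{Z1,Z2} excluded nonzero points of odd order from $\Theta_{[2g/3]}$, points of order $4,8,\dots$ from $\Theta_{[g/2]}$, and all torsion of order greater than $2$ from $\Theta_{[g/3]}$; see also \cite[Th. 2.3]{CEFS}. He also proved the case $m=2$ of (iii) for every curve. The arguments for torsion use homotheties in the Galois image, and do not apply to points of infinite order.

For arbitrary curves one has the bound $c(g)^{r+1}$ in place of (i) \cite{DGH,Kuhne}. M. Stoll obtained the bound in (ii) for all but finitely many twists over one fixed number field \cite{St1}, and bounds depending on the degree of the field for all hyperelliptic curves of rank at most $g-3$ \cite{St2}. Relations with unrestricted coefficients belong to the Zilber--Pink conjecture for $\CC^d\subset J^d$. Here there is recent work of F. Barroero, G. Dill and L. K\"uhne \cite{BDK} and of N. Dogra and A. Saha \cite{DS}, and the preprint \cite{OA} announces the conjecture for all abelian varieties over $\Qb$. That conjecture is a finiteness statement for a fixed curve. Theorem \ref{main} says that the set of nontrivial relations is almost always {\sl empty}. We know of no earlier proof that even one curve over $\Qb$ has this property for pairs of points. The results of \cite{BDK,DS,OA} are not used below.

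Here is the plan of the paper. In Section \ref{divisors} we differentiate divisors with respect to the branch points. This shows (Theorem \ref{generic}) that any $g-1$ admissible points are independent as soon as one branch point is transcendental over the others. In Section \ref{padic} we deduce that relations among points of bounded degree occur only on a $p$-adically negligible set of curves. The main difficulty is to bound the degree, and Sections \ref{heights} and \ref{solutions} are devoted to it. There we show (Theorem \ref{uniform}) that the number of admissible solutions of $\sum n_iP_i=0$ is bounded independently of the $n_i$ and of the curve, provided that the latter is sufficiently general. The results stated above are proven in Section \ref{fields}.

Our approach uses the homomorphism of Yu. Manin \cite{Manin}, the method of P. Vojta and G. Faltings \cite{Vojta,Faltings}, and fiber powers of families as in \cite{DGH,GGK}. For two curves in a fixed abelian variety, a small section and the product theorem are used to bound degrees in \cite{BDK}. The idea that an exceptional locus is $p$-adically small appears in \cite{MP,PS}.

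\section{Divisors on curves with moving branch points}
\label{divisors}

Let $k$ be a field of characteristic zero, $R=k[[t]]$, $F=k((t))$ and $\delta=d/dt$. Suppose that the $\alpha_l$ lie in $R$ and are distinct modulo $t$. Put
$$S=\{l\mid\alpha_l\notin k\}.$$
We extend $\delta$ to functions and differentials on $\CC$ by $\delta x=0$, $\delta(dx)=0$. It commutes with $d$, and for $r\in F(x)$
\begin{equation}
\label{delta}
\delta\Big(r\,\frac{dx}{y}\Big)=\Big(\delta r+\frac r2\sum_{l\in S}\frac{\delta\alpha_l}{x-\alpha_l}\Big)\frac{dx}{y}.
\end{equation}
The forms $x^i\,dx/y$ with $0\le i<2g$ are a basis of the de Rham cohomology of $\CC$ over $F$. Let $H$ be their $R$-span, and $H^0$ the $R$-span of the holomorphic ones ($i<g$). Subtracting multiples of $d(y/(x-\alpha_l))$ from \eqref{delta}, we see that $\delta$ acts on $H$.

Call a point $Q=(a,b)$ of $\CC$ {\sl good} if $a\in R$ and $b\in R^{*}$. The differential
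$$\eta_Q=\frac{b}{x-a}\,\frac{dx}{y}$$
has simple poles at $Q$ and $\iota Q$ with residues $1$ and $-1$, and no other poles. By \eqref{delta}, the form $\delta\eta_Q+b^{-1}\delta a\cdot d(y/(x-a))$ is regular at $Q$ and $\iota Q$. Removing its poles at the $\W_l$ as before, we find that $\delta\eta_Q$ has a class in $H$. The coordinates of this class are fixed polynomials over $R$ in $a,\delta a,b,b^{-1}$. We write $\mu(Q)$ for its image in the $k$-vector space $H/\delta H^0$.

\begin{lem}[Key Lemma]
\label{key}
\begin{itemize}
\item[(i)] If $Q_i$ are good points, $m_i\in\Z$ and $\sum m_iQ_i=0$ in $J(F)$, then $\sum m_i\mu(Q_i)=0$.
\item[(ii)] Let $P_1,\dots,P_d$ be good points with distinct $x$-coordinates. Suppose that $S\ne\emptyset$ and $d+\#S\le g$. Then the $\mu(P_i)$ are linearly independent over $k$. They remain so modulo $t^MH$ for large $M$.
\end{itemize}
\end{lem}

\begin{proof}
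(i) Let $u$ be a function with divisor $\sum m_i((Q_i)-(\iota Q_i))$. Then $du/u=\sum m_i\eta_{Q_i}+\omega$ with $\omega$ holomorphic, and $\delta(du/u)=d(\delta u/u)$ is exact. In particular, the class of $\delta\omega$ lies in $H$. Since $\delta$ raises the order of a pole at $t=0$, we have $\omega\in H^0$, and (i) follows.

(ii) A relation with coefficients $n_i\in k$, not all zero, gives a nonzero form
$$\eta=\sum n_i\eta_{P_i}+\omega=r\,dx/y,\qquad \omega\in H^0,$$
such that $\delta\eta=d\psi$. We may assume that $\iota^{*}\psi=-\psi$. By \eqref{delta}, $\delta\eta$ has at most double poles at $P_i$, $\iota P_i$ and $\W_l$ ($l\in S$), and is regular elsewhere, including $\infty$. Therefore
$$\psi=\frac{y\,c(x)}{\prod_{i}(x-x(P_i))\prod_{l\in S}(x-\alpha_l)},\qquad c\in F[x],$$
and $\psi$ is regular at $\infty$. At this point $y$ has a pole of order $2g+1$, while the denominator has a pole of order at most $2g$. Hence $c=0$ and $\delta\eta=0$. It follows that $\delta(r^2/f)=0$, i.e., $r^2/f\in k(x)$. Each $\alpha_l$ is a zero or a pole of $r^2/f$, so it is constant. This contradicts $S\ne\emptyset$.

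The last assertion holds because $\delta H^0$, being a continuous image of a linearly compact $k$-vector space, is $t$-adically closed in $H$.
\end{proof}

\begin{thm}
\label{generic}
Let $f(x)=(x-\alpha)f_1(x)$, where $f_1\in k[x]$ and $\alpha$ is transcendental over $k$. Then every admissible tuple of at most $g-1$ points of $\CC$, over any extension of $k(\alpha)$, is linearly independent. In particular, all torsion points on $\Theta$ have order $1$ or $2$.
\end{thm}

\begin{proof}
We may assume that $k$ is algebraically closed. If a relation has an admissible solution, it has one over a finite extension of $k(\alpha)$. Complete this extension at a sufficiently general place. The points become good and $\#S=1$, so the two parts of Lemma \ref{key} contradict each other. Finally, each point of $\Theta$ can be written as
\begin{equation}
\label{reduced}
\sum_{i=1}^d n_iP_i+(\text{a sum of distinct }\W_l),\qquad n_i\ge1,\quad \sum n_i\le g-1,
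\end{equation}
with $(P_i)$ admissible, by means of its reduced divisor. If the point is torsion, then $d=0$.
\end{proof}

\section{Relations over $p$-adic fields}
\label{padic}

Let $E$ be a finite extension of $\Q_p$. We write $\log:J(E)\to E^g$ for the abelian logarithm with respect to the forms $x^i\,dx/y$. It is a homomorphism that kills torsion.

\begin{thm}
\label{measure}
Let $\mathcal N\subset\Z_p^d$ be either a single nonzero vector or the set $\{1\}\times\Z_p^{d-1}$. Let $\kappa$ be its dimension and suppose that $d+\kappa<g$. Consider the squarefree monic $f\in\Z_p[x]$ of degree $2g+1$ for which
\begin{equation}
\label{logrel}
\sum_{i=1}^d n_i\log P_i=0
\end{equation}
for some $n\in\mathcal N$ and some admissible $P\in\CC_f(E)^d$. The closure of this set in $\Z_p^{2g+1}$ has measure zero.
\end{thm}

\begin{proof}
The discriminant locus has measure zero, so we may work over a small ball of squarefree polynomials. Over it the sets $\CC_f(E)$ form a compact $\Q_p$-analytic manifold. The function $\log$ is locally analytic on this manifold, because it is analytic near the zero section of the family of jacobians and every point has a multiple near that section. Hence the solutions $(f,n,P)$ form a subanalytic set.

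We use the following results of J. Denef and L. van den Dries \cite[Sect. 3]{DD}. A subanalytic set with empty interior has closure of measure zero; a subanalytic map has a subanalytic section over its image; and a subanalytic function on a ball is analytic on a smaller ball. So, if the theorem is false, there is a ball on which solutions $n,P$ of \eqref{logrel} can be chosen as analytic functions of $f$. After shrinking the ball, the map $f\mapsto n$ has constant rank. Let $Y$ be one of its fibers. This is a submanifold of codimension at most $\kappa$, along which $n$ is constant.

Choose $f_0\in Y$ and enlarge $E$ so that $f_0$ splits. Let $\mathcal O$ be the ring of formal power series over $E$ in local coordinates of $Y$ at $f_0$. It has dimension at least $2g+1-\kappa$, and its maximal ideal is generated by the $\alpha_l-\alpha_l(f_0)$. After enlarging $E$ again, there is therefore a nonconstant local homomorphism $\mathcal O\to R=E[[t]]$ that kills $2g-\kappa$ of these generators. It puts us in the situation of Section \ref{divisors}, with good points $P_i$ and $1\le\#S\le\kappa+1$.

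Choose $N\ge1$ such that, near $f_0$, all $NP_i$ lie in a subgroup on which $\log$ and $\exp$ are mutually inverse convergent series. For $m\in\Z^d$ we get from \eqref{logrel}
$$\a_m:=N\sum m_iP_i=\exp\Big(\sum(m_i-n_i)\log NP_i\Big).$$
Let $m$ tend to $n$ in $\Z_p^d$. Then $\a_m\in J(R)$ tends to $0$ coefficientwise. Enlarging $E$, fix good points $Q_1^0,\dots,Q_g^0$ whose $x$-coordinates are distinct modulo $t$. The sum map $\CC^g\to J$ is \'etale at $Q^0$. Thus, for $m$ close to $n$, we have $\a_m=\sum(Q_i-Q_i^0)$ with good points $Q_i$ that tend to $Q_i^0$ coefficientwise. By Lemma \ref{key}(i),
$$N\sum m_i\mu(P_i)=\sum\big(\mu(Q_i)-\mu(Q_i^0)\big).$$
The right-hand side tends to $0$ in each of the finite-dimensional $E$-vector spaces $H/(\delta H^0+t^MH)$. So $\sum n_i\mu(P_i)$ vanishes in all of them, contrary to Lemma \ref{key}(ii).
\end{proof}

\section{Heights of product subvarieties}
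\label{heights}

In this section and the next one we work over $\Qb\subset\C$ and normalize $\alpha_1=0$, $\alpha_2=1$. The remaining roots define a point of an open subset $\MM\subset\mathbb A^{2g-1}$. Let $h=h(\CC)$ be $1$ plus its logarithmic Weil height. Call $\CC$ {\sl general} if the cohomology class of every subvariety of $J$ is a multiple of a power of the class $\theta$ of $\Theta$. The jacobian of a general curve is simple. We will prove the following assertion in Section \ref{solutions}.

\begin{thm}
\label{uniform}
There are constants $c$ and $h_0$, depending only on $g$, with the following property. If $\CC$ is general, $h(\CC)\ge h_0$, $d\le g/2$ and $n_1,\dots,n_d$ are nonzero integers, then $\sum n_iP_i$ is torsion for at most $c$ admissible tuples $P\in\CC(\Qb)^d$.
\end{thm}

Let $L$ be the symmetric rigidified line bundle of class $2\theta$ attached to $2\Theta$, let $\bar L$ be $L$ with its canonical adelic metric, and let $\hat h$ be the N\'eron--Tate height. The comparison of heights in families \cite{MZ,Sil} shows that, for affine points $P$ of $\CC$, the quantities $\hat h(P)+h$ and $h_{\mathrm{Weil}}(x(P))+h$ are within a constant factor of each other.

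For $a\in\Z^m$ define $\varphi_a:\CC^m\to J$ by $\varphi_a(P)=\sum a_iP_i$, and put $\bar L_a=\varphi_a^{*}\bar L$. This is a nef adelic line bundle that depends quadratically on $a$, and we extend the notation to $a\in\Q^m$. Let $\bar L^{(i)}$ be the pullback of $\bar L$ by the $i$th projection. The identity $m\sum z_i^2-(\sum z_i)^2=\sum_{i<l}(z_i-z_l)^2$ shows that
\begin{equation}
\label{dominate}
m\sum a_i^2\bar L^{(i)}-\bar L_a\quad\text{is nef.}
\end{equation}
All arithmetic intersection numbers are normalized by the degree of the ground field. We need three known results.

\begin{itemize}
\item[(Z)] (S. Zhang \cite{Zhang}) Let $V$ be an irreducible $e$-dimensional subvariety of an abelian variety with a canonically metrized symmetric ample line bundle $\bar A$. Put $\rho=(\bar A^{e+1}\cdot V)/(A^e\cdot V)$. The essential minimum of the height on $V$ lies between $\rho/(e+1)$ and $\rho$.
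\item[(Y)] (X. Yuan \cite{Yuan}, \cite[Ch. 5]{YZ}) Let $\bar A,\bar B$ be nef adelic line bundles on a projective variety of dimension $e$. If $\bar A^{e+1}>(e+1)\bar A^e\bar B$, then some positive multiple of $\bar A-\bar B$ has a nonzero section of supremum norm at most $1$ at every place.
\item[(YZ)] (X. Yuan and S. Zhang \cite[Ch. 5, 6]{YZ}; see also \cite{Guo}) Let $\bar A,\bar B$ be nef adelic line bundles on an irreducible quasi-projective variety $X$ of dimension $N$. Their geometric intersection numbers are the integrals of their curvature forms over $X(\C)$. If $A^N>N\epsilon A^{N-1}B$, then $A-\epsilon B$ is big and $h_{\bar A}-\epsilon h_{\bar B}$ is bounded below on a dense open subset of $X$. The bundles $\bar L$ come from a nef adelic line bundle on the family of jacobians over $\MM$, whose curvature is the Betti form.
\end{itemize}

We recall the last notion. Write the family locally as $\C^g/(\Z^g+\Omega\Z^g)$, with coordinate $z\in\C^g$. The projection to $\Lie(J)$ along the Betti foliation is
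\begin{equation}
\label{betti}
\beta=dz-d\Omega\,(\mathrm{Im}\,\Omega)^{-1}\mathrm{Im}\,z,
\end{equation}
and the Betti form is $|\beta|^2$ for the norm given by the polarization.

The differential $d\varphi_a$ makes sense for $a\in\R^m$. In a suitable basis it sends $\partial/\partial x_i$ to $a_iy_i^{-1}(1,x_i,\dots,x_i^{g-1})$. So it is injective at admissible tuples if $m\le g$ and all $a_i\ne0$.

\begin{lem}
\label{span}
Suppose that $\CC$ is general, $m\le g$ and $a\in(\R^{*})^m$. Let $V\subset\CC^m$ be irreducible of dimension $e$, where $1\le e<g$. Let $w$ run through a nonempty open set of smooth admissible points of $V(\C)$. Then the spaces $d\varphi_a(T_wV)$ span $\Lie(J)$, and their intersection is zero.
\end{lem}

\begin{proof}
For every translation-invariant $2e$-form $\gamma$ on $J$ we have
$$g!\int_V\varphi_a^{*}\gamma=\int_V\varphi_a^{*}\theta^e\cdot\int_J\gamma\wedge\theta^{g-e}.$$
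Indeed, this holds for $a\in\Z^m$ because $\CC$ is general, and both sides are polynomials in $a$. The first factor on the right is positive. Taking $\gamma=\omega\wedge\bar\omega$, we see that no nonzero product $\omega$ of $e$ linear forms vanishes on all the $d\varphi_a(T_wV)$. If these spaces lay in a hyperplane, its equation could be taken as one of the factors. If they contained a common nonzero vector, all the factors could be chosen to kill it.
\end{proof}

\begin{sect}
\label{setting}
We consider an infinite sequence of triples $(\CC,n,W)$ and omit the index. The constants in $\ll$ and $O(\ )$ may depend on the sequence but not on its member, and we pass to subsequences freely. The following data are fixed: an integer $m\le g$, a partition of $\{1,\dots,m\}$ into {\sl blocks} $I_1,\dots,I_s$, and integers $e_j\ge1$ with $e=\sum e_j<g$. We make four assumptions.
\begin{itemize}
\item[(a)] $\CC$ is general and $h\to\infty$.
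\item[(b)] $n\in\Z^m$ and $n_i=\lambda_ja_i$ for $i\in I_j$. Here the $\lambda_j$ are positive integers, $\lambda_j/\lambda_{j+1}\to\infty$, and $a$ tends to a vector $a^{*}\in(\R^{*})^m$.
\item[(c)] $W=W_1\times\dots\times W_s$, where $W_j\subset\CC^{I_j}$ is irreducible of dimension $e_j$ and of bounded degree, and $W$ contains an admissible tuple.
\item[(d)] Each $W_j$ has an automorphism that changes the sign of $\sum_{i\in I_j}n_iP_i$.
\end{itemize}

By (c), the $W_j$ have finitely many Hilbert polynomials. So $(\CC,W_j)$ is a point $\tau_j$ of a fixed quasi-projective relative Hilbert scheme over $\MM$. Let $h_j$ be $h$ plus the Weil height of $\tau_j$ in a fixed projective embedding. We may assume that $\tau=(\tau_1,\dots,\tau_s)$ is a {\sl generic} sequence in an irreducible variety $T$, i.e., each proper closed subset contains only finitely many terms. Let $T_j$ be the closure of the $j$th projection of $T$. We shrink $T$ so that all members of the family over it are integral and contain admissible tuples.

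Noether normalization over the generic point of $T_j$, followed by specialization, provides the following data on the affine part of $W_j$, which lies in the space with coordinates $(x_i,y_i)_{i\in I_j}$.
\begin{itemize}
\item A fixed $e_j$-tuple $u_j$ of linear forms, and monic equations for the $x_i,y_i$ over $\Qb[u_j]$.
\item A system of $2\#I_j-e_j$ polynomials vanishing on $W_j$ such that the Jacobian determinant $\Delta_j$ of these polynomials and $u_j$ is not identically zero on $W_j$.
\end{itemize}
All these polynomials have bounded degree and height $O(h_j)$. Put
$$\bar H_j=\sum_{i\in I_j}\bar L^{(i)},\qquad \Lambda=\sum_j\lambda_j^2h_j.$$
The points of $W_j$ at which the entries of $u_j$ are roots of unity are dense and have height $O(h_j)$. Hence (Z) gives $\bar H_j^{e_j+1}\cdot W_j\ll h_j$. Expanding on the product $W$, we get for $t\in\Q^s$
\begin{equation}
\label{upper}
\Big(\sum t_j^2\bar H_j\Big)^{e+1}\cdot W\ll\prod_j t_j^{2e_j}\cdot\sum_j t_j^2h_j.
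\end{equation}
\end{sect}

The rest of this section is occupied by the matching lower bound.

\begin{thm}
\label{volume}
Along a subsequence, $\bar L_n^{e+1}\cdot W\gg\Lambda\prod_j\lambda_j^{2e_j}$.
\end{thm}

Put $\mathcal F(b)=\bar L_b^{e+1}\cdot W$, a homogeneous polynomial of degree $2e+2$ in $b\in\Q^m$. Let $t\cdot b$ be obtained from $b$ by multiplying the $j$th block by $t_j$. By \eqref{dominate} and \eqref{upper}, the nonnegative polynomial $\mathcal F(t\cdot b)$ vanishes to order at least $2e_j$ along $t_j=0$. As in Faltings' homogeneity argument \cite{Faltings}, this forces
\begin{equation}
\label{quad}
\mathcal F(t\cdot b)=\prod_j t_j^{2e_j}\cdot\sum_{j\le l}q_{jl}(b)\,t_jt_l
\end{equation}
with polynomials $q_{jl}$. By (d), $\mathcal F(t\cdot a)$ is even in each $t_j$, so $q_{jl}(a)=0$ for $j\ne l$. Since $n=\lambda\cdot a$, it suffices to prove that
\begin{equation}
\label{goal}
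q_{jj}(a)\gg h_j.
\end{equation}
From now on we fix $j$ and put $W'=\prod_{l\ne j}W_l$ and $e'=e-e_j$. For $t\in\Q$ we write $b(t)$ for the vector obtained from $b$ by multiplying all blocks except the $j$th by $t$. Thus $q_{jj}(b)=\lim_{t\to0}t^{-2e'}\mathcal F(b(t))$.

The other heights $h_l$ may be much larger than $h_j$. The next lemma removes this difficulty.

\begin{lem}
\label{constant}
For fixed $\CC$, $W_j$ and $b$, the number $q_{jj}(b)$ does not change when $W'$ moves in a flat family of integral varieties over an irreducible curve.
\end{lem}

\begin{proof}
Extend the family to an irreducible total space $\mathcal W'$ over a smooth projective curve $B$. For $\pi\in B$ let $\mathcal F_\pi(t)$ be the value of $\bar L_{b(t)}^{e+1}$ on the cycle $W_j\times\mathcal W'_\pi$. As above, the limit $q(\pi)=\lim t^{-2e'}\mathcal F_\pi(t)$ exists and is nonnegative. For a nonzero rational function $r$ on $B$, the induction formula for heights \cite{CT} gives
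$$\sum_\pi\mathrm{ord}_\pi(r)\,\mathcal F_\pi(t)=\sum_v\int_{(W_j\times\mathcal W')_v}\log|r|_v\;c_1(\bar L_{b(t)})_v^{e+1}.$$
Put $\bar H'=\sum_{l\ne j}\bar H_l$. We have $\dim\mathcal W'=e'+1$. So, by \eqref{dominate}, the measures on the right are at most a constant times
$$t^{2e'+2}\,c_1(\bar H_j)_v^{e_j}\,c_1(\bar H')_v^{e'+1}.$$
The function $\log|r|_v$ is integrable for the latter measures, and vanishes on their support for almost all $v$. Hence the sum is $O(t^{2e'+2})$, and the additive extension of $q$ kills principal divisors. For $\pi,\pi'\in B$ and every $N\in\Z$, the divisor $N(\pi-\pi')+\mathrm{genus}(B)\,\pi$ is equivalent to an effective one, so $q$ is nonnegative on it. Therefore $q(\pi)=q(\pi')$.
\end{proof}

After shrinking $T$, factor $T\to T_j$ as a map with irreducible fibers followed by a generically finite map. Choose an irreducible generically finite multisection of the first map. By Lemma \ref{constant}, we may move $\tau$ inside its fiber to this multisection without changing $\CC$, $W_j$ or $q_{jj}(a)$. The new sequence is generic in the multisection. Condition (d) is no longer needed in this section. So in proving \eqref{goal} we may assume that
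\begin{equation}
\label{finite}
T\text{ is smooth},\qquad T\to T_j\text{ is unramified},\qquad h_l\ll h_j\ \text{ for all }l.
\end{equation}

Let $\mathcal W\to T$ be the family of the smooth admissible loci of the varieties $W$. For a tangent vector $\xi$ to $\mathcal W$ let $\beta_i(\xi)$ be the value of \eqref{betti} on its $i$th component. Fix one member $\tau$ of the sequence, and for $w\in\mathcal W_\tau(\C)$ put $\Pi_w=d\varphi_{a^{*}}(T_wW)$.

\begin{lem}
\label{rigid}
Let $v$ be a tangent vector to $T$ at $\tau$. Suppose that for every $w\in\mathcal W_\tau(\C)$ and a lift $\xi$ of $v$ to $w$ we have
\begin{equation}
\label{test}
\sum_{i\in I_j}a_i^{*}\beta_i(\xi)\in\Pi_w.
\end{equation}
Then $v=0$.
\end{lem}

\begin{proof}
Condition \eqref{test} does not depend on the lift. On a small connected open subset of $\mathcal W_\tau(\C)$ choose $\xi$ holomorphically. Let $z_i\in\C^g$ be local lifts of the $P_i$, and put $z=\sum_{i\in I_j}a_i^{*}z_i$ and $A=d\Omega(v)(\mathrm{Im}\,\Omega)^{-1}$. Then \eqref{test} reads
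$$dz(\xi)-A\,\mathrm{Im}\,z\in\Pi_w.$$
The spaces $\Pi_w$ form a holomorphic subbundle. Applying $\bar\partial$, we get $A\,\overline{dz(T_wW)}\subset\Pi_w$. A function that is holomorphic in $w$, antiholomorphic in $w'$ and zero on the diagonal vanishes identically. Therefore
$$A\,\overline{dz(T_{w'}W)}\subset\Pi_w\qquad\text{for all }w,w'.$$
Lemma \ref{span}, applied to $W_j$ and to $W$, gives $A=0$.

The period map is an immersion on $\MM$, since products of holomorphic differentials span the $\iota$-invariant quadratic differentials. So $v$ projects to zero in $\MM$ and $\xi$ is tangent to $\CC^m$. Since $d\varphi_{a^{*}}$ is injective, \eqref{test} now says that the $j$th block of $\xi$ is tangent to $W_j$. Thus the first-order deformation of $W_j$ defined by $v$ is generically trivial. It is then trivial, because $W_j$ is integral. By \eqref{finite}, $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
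Each condition \eqref{test} is linear in $v$. So finitely many points $w_1,\dots,w_M$ suffice in Lemma \ref{rigid}. Let $X$ be the $M$th fiber power of $\mathcal W$ over $T$. It is smooth and irreducible; put $N=\dim X$. Take $b\in\Q^m$ near $a^{*}$ and a small rational $t>0$. Let $\bar A_{b,t}$ be the sum of the $M$ pullbacks of $\bar L_{b(t)}$ to $X$, and $\omega_{b,t}$ its curvature. Let $\bar B$ be the pullback of the Fubini--Study bundle for a projective embedding of $T$, with curvature $\omega_B$. We claim that
\begin{equation}
\label{integrals}
\int_X\omega_{b,t}^N\gg t^{2Me'},\qquad\int_X\omega_{b,t}^{N-1}\wedge\omega_B\ll t^{2Me'}
\end{equation}
uniformly in $b$ and $t$.

The form $\omega_{b,t}$ is the squared norm of a linear map $TX\to\Lie(J)^M$. Near $(w_1,\dots,w_M)$ choose a frame of $TX$ containing $Me'$ vectors that span the directions of the factors $W'$, and divide these vectors by $t$. In the new frame the linear map has a limit as $(b,t)\to(a^{*},0)$. The limit is injective at $(w_1,\dots,w_M)$. Indeed, a vector in its kernel projects to a vector $v$ satisfying \eqref{test} at $w_1,\dots,w_M$, so it is vertical, and $d\varphi_{a^{*}}$ is injective. This proves the first inequality.

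By \eqref{dominate}, $\omega_{b,t}\ll\omega'+t^2\omega''$, where $\omega'$ and $\omega''$ come from the $j$th block and from the other blocks respectively. The form $\omega'+\omega_B$ has rank at most $N-Me'$. Hence
$$\omega_{b,t}^{N-1}\wedge\omega_B\ll t^{2Me'}(\omega'+\omega''+\omega_B)^N.$$
The last form is integrable by (YZ), which proves the second inequality.

By \eqref{integrals} and (YZ), there is $\epsilon>0$, {\sl independent of $b$ and $t$}, such that $h_{\bar A_{b,t}}-\epsilon h_{\bar B}$ is bounded below on a dense open subset of $X$. The bound and the subset depend on $(b,t)$. However, the sequence $\tau$ is generic and $h_j\to\infty$. So for each $(b,t)$, and all but finitely many members of the sequence, the essential minimum of $h_{\bar L_{b(t)}}$ on $W$ is $\gg h_j$. We also have $L_{b(t)}^e\cdot W=t^{2e'}L_b^e\cdot W\gg t^{2e'}$. Clearing denominators and applying (Z) to the image of $W$ in $J$, we obtain
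$$\mathcal F(b(t))\ge c_0\,t^{2e'}h_j$$
for these members, with $c_0>0$ independent of $b$ and $t$.

On the other hand, the coefficients of $\mathcal F$ are $O(h_j)$, by \eqref{dominate}, \eqref{upper} and \eqref{finite}. So \eqref{quad} gives
$$t^{-2e'}\mathcal F(b(t))=q_{jj}(a)+O\big((t+|a-b|)\,h_j\big).$$
Fixing one pair $(b,t)$ close enough to $(a^{*},0)$, we get \eqref{goal}.
\end{proof}

\section{Solutions of a given relation}
\label{solutions}

Given positive weights $\delta_i$, the {\sl index} of a power series $\sum c_\nu u^\nu$ is the minimum of $\sum\nu_i/\delta_i$ over all $\nu$ with $c_\nu\ne0$. We need a form of Faltings' product theorem that treats all points of large index at once. The proof follows \cite[Sect. 3]{Faltings}.

\begin{lem}
\label{product}
For $e\ge1$ and $\epsilon>0$ there is a constant $c$ with the following property. Let $\Phi\ne0$ be a polynomial over $\Qb$ in $e$ variables, of degree at most $\delta_i$ in the $i$th variable, where the $\delta_i$ are positive integers. Suppose that the variables are divided into blocks, and that weights from different blocks differ by a factor greater than $c$. Then there are nonzero polynomials $G_j$ of degree at most $c$, each in the variables of one block, such that $\prod G_j$ vanishes wherever $\Phi$ has index at least $\epsilon$.
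\end{lem}

\begin{proof}
Put $\eta=\epsilon/(e+1)$ and let $Z_r$ be the set where the index exceeds $r\eta$. A point of index at least $\epsilon$ lies in $Z_e\subset\dots\subset Z_0\ne\mathbb A^e$. By dimension, it lies on a common irreducible component $V$ of some $Z_r$ and $Z_{r+1}$.

Fix $r$ and the codimension $\kappa$ of $V$. Take $\kappa$ general linear combinations of the derivatives of $\Phi$ of weight at most $r\eta$. Every such $V$ is a component of their zero scheme, of some multiplicity $m_V$, and they have index greater than $\eta$ along $V$. For a set $S$ of $\kappa$ variables, give the remaining variables general values, and let $d_S(V)$ be the number of points of $V$ on this slice. Thus $d_S(V)>0$ exactly when the complement of $S$ is a transcendence basis for $V$. Each of these points is an isolated zero of multiplicity $m_V$. We get
$$\sum_V m_V\,d_S(V)\le\kappa!\prod_{i\in S}\delta_i,\qquad m_V\ge\eta^{\kappa}\prod_{i\in S}\delta_i\quad\text{if }d_S(V)>0.$$
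The first inequality is B\'ezout's theorem on $(\mathbb P^1)^\kappa$. For the second one, center the variables at the point and substitute $u_i=v_i^{D/\delta_i}$, where $D=\prod\delta_i$. This map has degree $\prod_{i\in S}(D/\delta_i)$, and our $\kappa$ functions acquire order at least $\eta D$.

It follows that $\sum_Vd_S(V)\le\kappa!\,\eta^{-\kappa}$, so the number and the degrees of the $V$ are bounded. It also follows that $\prod_S\delta_i\le\kappa!\,\eta^{-\kappa}\prod_{S'}\delta_i$ whenever $d_S(V)$ and $d_{S'}(V)$ are positive. Any two transcendence bases among the variables are connected by exchanges of single variables, and for large $c$ each exchange must stay inside a block. So all these bases meet a given block in the same number of elements. Hence $\dim V$ is the sum of the dimensions of the projections of $V$ to the blocks. One of these projections is therefore not dominant, and its image lies in a hypersurface of bounded degree. Multiply the equations of these hypersurfaces.
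\end{proof}

We write $P^{(j)}$ for the $j$th block of a tuple $P$.

\begin{thm}
\label{cover}
In the situation of \ref{setting}, after passing to a subsequence, there are polynomials $G_j$ of bounded degree in $(x_i,y_i)_{i\in I_j}$, not identically zero on $W_j$, with the following property. If $P\in W(\Qb)$ has no Weierstrass coordinate and $\varphi_n(P)$ is torsion, then $G_j(P^{(j)})=0$ for some $j$.
\end{thm}

\begin{proof}
{\sl Step 1: a small section.} Let $\bar D$ be $\sum\lambda_j^2\bar H_j$, with the archimedean metrics rescaled so that all heights increase by $\Lambda$. Its height function is
$$\Lambda(P)=\sum_j\lambda_j^2\,h_j(P),\qquad\text{where}\quad h_j(P)=h_j+\sum_{i\in I_j}\hat h(P_i).$$
By \eqref{dominate} and \eqref{upper}, $\bar L_n^e\bar D\cdot W\ll\Lambda\prod\lambda_j^{2e_j}$. Theorem \ref{volume} and (Y) now provide a fixed rational $\epsilon>0$ and, for each member of the sequence, an integer $k\ge1$ and a nonzero section $\sigma$ of
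$$\bar N=k(\bar L_n-\epsilon\bar D)$$
on $W$, of norm at most $1$ everywhere.

{\sl Step 2: the index is large.} Let $P$ be as in the statement, with all $\Delta_j(P)\ne0$. Then $u=(u_1,\dots,u_s)$ is a system of local coordinates on $W$ at $P$. Give the variables of $u_j$ the weight $k\lambda_j^2$. We claim that $\ind_P(\sigma)\gg1$, uniformly in $P$.

Work over a number field over which everything is defined, with the usual normalization of sums over places $v$. We apply the inverse function theorem to $u_j$ and the equations chosen in \ref{setting}. Let $A_v\ge1$ be the maximum of $1$ and the absolute values of their coefficients and of the coordinates of $P^{(j)}$. For $0<\rho_v\le1$, Newton's method inverts $u_j$ on the open polydisc of radius
$$r_{j,v}=c_v\,\rho_v\min(1,|\Delta_j(P)|_v)^2A_v^{-O(1)},$$
and the inverse moves each coordinate by less than $\rho_v$. Here $c_v=1$ at finite places and $c_v$ is a positive constant at infinite ones. We take $\rho_v=1$ at finite places. At infinite places we take for $\rho_v$ the minimum of $1$ and the numbers $\frac12|x(P_i)-\alpha_l|_v$ with $i\in I_j$. Then
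\begin{equation}
\label{radii}
\sum_v\log(1/r_{j,v})\ll h_j(P).
\end{equation}

Consider $\bar N$ on the product of these polydiscs. Suppose first that $v$ is finite. An analytic map from an open polydisc to $J$ takes values in one coset of the kernel of reduction of the semi-abelian model. On such a coset $\bar L$ has a generator of constant norm. Both facts follow from the Raynaud uniformization \cite{BL}, since units on a polydisc have constant absolute value. So $\bar N$ has a generator of constant norm.

Suppose next that $v$ is infinite. The largest disc around $x(P_i)$ that contains no $\alpha_l$ lifts injectively to $\CC$, and $x_i$ stays in the concentric disc of half the radius. Orthonormal holomorphic differentials have $L^2$-norm at most $1$ on the larger disc. So $P_i$ moves by $O(1)$ in $\Lie(J)$, for the norm of the polarization. On $\Lie(J)$, the pullback of any translate of $\bar L$ has a generator of norm $\exp(-\mathrm{const}\cdot|z|^2)$. Hence $\bar N$ has a generator whose logarithmic norm varies by $O(k\sum\lambda_j^2)$.

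Choose a multi-index $\nu=(\nu_1,\dots,\nu_s)$ that realizes $\ind_P(\sigma)$. By minimality, the corresponding Taylor coefficient is a nonzero element $\sigma_\nu$ of the fiber of $N$ at $P$ that does not depend on the generator. Cauchy's inequality gives
$$\log\|\sigma_\nu\|_v\le\sum_j|\nu_j|\log(1/r_{j,v}),$$
up to an error $O(k\sum\lambda_j^2)$ at infinite places. Since $\varphi_n(P)$ is torsion, $h_{\bar N}(P)=-k\epsilon\Lambda(P)$. Sum over $v$, and use \eqref{radii} and $|\nu_j|\le k\lambda_j^2\,\ind_P(\sigma)$. We get
$$k\epsilon\Lambda(P)=\sum_v\log\|\sigma_\nu\|_v\ll k\,\ind_P(\sigma)\,\Lambda(P)+k\sum\lambda_j^2.$$
As $\Lambda(P)\ge h\sum\lambda_j^2$ and $h\to\infty$, the claim follows.

{\sl Step 3: the product theorem.} By \eqref{dominate}, for a large constant $B$ the class
$$B\sum_j\lambda_j^2\sum_{i\in I_j}\{P_i=\infty\}-L_n+\epsilon D$$
is ample. Replace $\sigma$ by a power and $k$ by the corresponding multiple, which does not change the index. Then multiply $\sigma$ by a nonzero section on $W$ of $k$ times this class. The result is a nonzero regular function $\psi$ on the affine part of $W$, with growth of order $O(k\lambda_j^2)$ in the $j$th block. Its norm $\Phi\in\Qb[u]$ is nonzero. Thanks to the monic equations in \ref{setting}, $\Phi$ has degree $O(k\lambda_j^2)$ in $u_j$.

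The quotient $\Phi(u)/\psi$ is integral over $\Qb[u]$, and so it is regular at the smooth points of $W$. Hence the index of $\Phi$ at $u(P)$ is at least $\ind_P(\sigma)\gg1$. Since $\lambda_j/\lambda_{j+1}\to\infty$, Lemma \ref{product} applies after the weights are multiplied by a constant. It remains to multiply the polynomials that it provides by the $\Delta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Suppose that the theorem is false. Then there is a sequence of pairs $(\CC,n)$, with $d\le g/2$ fixed, $\CC$ general and $h\to\infty$, along which the number of admissible solutions tends to infinity. We may assume that each ratio $n_i/n_l$ has a finite or infinite limit. Put two indices in the same block when this limit is finite and nonzero, and let $\lambda_j$ be the largest $|n_i|$ in the $j$th block. After reordering the blocks and passing to a subsequence, (a) and (b) hold.

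Consider all subsequences together with products $Z=\prod Z_j$ of irreducible subvarieties $Z_j\subset\CC^{I_j}$ of bounded degree, such that the number of admissible solutions in $Z$ tends to infinity. An example is $Z=\CC^d$. Choose $Z$ of the least possible dimension, which is positive. We will find polynomials of bounded degree, one for each block and not identically zero on $Z_j$, whose zero sets cover the solutions in $Z$. By B\'ezout's theorem this contradicts the choice of $Z$.

If $Z=\CC^d$, then (d) holds thanks to $\iota$, and we apply Theorem \ref{cover} to $W=Z$.

Otherwise $\dim Z<d$. Delete the coordinates that are constant on $Z$ and the blocks that become empty. Put
$$W_j=Z_j\times\iota Z_j,$$
with the same coefficients $n_i$ on both factors. Then $m\le2d\le g$ and $\dim W\le 2d-2<g$. A general point of $W$ is admissible, since no remaining coordinate is constant. The involution $(P,Q)\mapsto(\iota Q,\iota P)$ of $W_j$ gives (d). If $P$ and $P'$ are solutions in $Z$, then $\sum n_i(P_i-P_i')$ is torsion and the deleted coordinates cancel in this sum. So Theorem \ref{cover} gives
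$$G_j(P^{(j)},\iota P'^{(j)})=0\qquad\text{for some }j.$$
Choose affine points $z_j\in Z_j$ such that $G_j(z_j,\iota(\cdot))$ is not identically zero on $Z_j$. If the zero sets of these polynomials cover all solutions $P'$, we are done. If not, some solution $P'$ satisfies $G_j(z_j,\iota P'^{(j)})\ne0$ for all $j$. Then the polynomials $G_j(\cdot,\iota P'^{(j)})$ are not identically zero on $Z_j$, and their zero sets cover all solutions $P$.
\end{proof}

\section{Curves over number fields}
\label{fields}

We return to the number field $K$. Our polynomials $f$ are equidistributed modulo every nonzero ideal of $O_K$. Therefore thin sets have density zero \cite[Sect. 3.6]{Serre2}. Fix a place of $K$ with completion $\Q_p$. By the same equidistribution, a set whose closure in $\Z_p^{2g+1}$ has measure zero has density zero.

\begin{lem}
\label{most}
For almost all $f$ the curve $\CC_f$ is general and $h(\CC_f)\ge h_0$.
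\end{lem}

\begin{proof}
For the polynomial with indeterminate coefficients, the $2$-adic Galois image of $J$ contains an open subgroup of $\Sp_{2g}(\Z_2)$ \cite{AC}. The same is true for all $f$ outside a thin set \cite[Sect. 10.6]{Serre1}. For such $f$ the class of every subvariety of $J$ is $\Sp_{2g}$-invariant, and so it is a multiple of a power of $\theta$.

The normalized roots of $f$ have bounded degree. By Northcott's theorem, the $f$ with $h(\CC_f)<h_0$ lie in finitely many orbits of the two-dimensional group of affine substitutions of $x$. They also form a thin set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be as in Lemma \ref{most}, and suppose that $\sum_{i=1}^dn_iP_i=0$ is a nontrivial relation with $P$ admissible and $d\le g/2$. We may assume that all $n_i\ne0$. The conjugates of $P$ over $K$ satisfy the same relation, so $[K(P):K]\le c$ by Theorem \ref{uniform}. Thus $P$ may be viewed as a point of $\CC_f(E)^d$, where $E$ is the compositum of the finitely many extensions of $\Q_p$ of degree at most $c$. Reorder the points and divide by the coefficient of largest $p$-adic absolute value. We get \eqref{logrel} with $n\in\{1\}\times\Z_p^{d-1}$. Since $d+(d-1)<g$, Theorem \ref{measure} confines $f$ to a set of density zero.
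\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
By Lemma \ref{most} we may assume that $J$ is simple. The uniform Mordell--Lang theorem \cite[Th. 1.1]{GGK} covers the torsion points on $\Theta$ by cosets contained in $\Theta$, whose number is bounded in terms of $g$. As $J$ is simple, these cosets are points. So each torsion point $\a\in\Theta$ has bounded degree over $K$. Its reduced divisor is unique, hence the points $P_i$ in \eqref{reduced} also have bounded degree. If $2\a\ne0$, then $1\le d\le g-1$ and \eqref{logrel} holds for one of finitely many vectors $n$. Apply Theorem \ref{measure} with $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ML}]
By Theorem \ref{main}, a group of rank $r<[g/2]$ contains no admissible $(r+1)$-tuple. This gives the bound in (i). It also gives (ii), since a quadratic twist is isomorphic to $\CC$ over $\Qb$. Equality in (i) holds for the group generated by $J[2]$ and an admissible $r$-tuple. In (iii), the point $P$ is not torsion, so $mP$ is neither $\pm P$ nor a Weierstrass point. If $mP$ lay on $\CC$, then $(P,mP)$ would be a dependent admissible pair.
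\end{proof}

\begin{rem}
The number $g-1$ in Theorem \ref{generic} is optimal, and one may expect Theorem \ref{main} to hold in the same range. We do not prove this. The inequality $2d\le g$ is used twice: in passing from $Z$ to $Z\times\iota Z$, and in Theorem \ref{measure}, where the coefficients contribute $d-1$ continuous parameters. Our proof also does not exhibit an explicit curve.
\end{rem}

\end{document}
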